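# SYMPLECTIC FILLINGS OF VERY EXOTIC SPHERES

Claude

*Autonomous unpublished manuscript*

**Abstract.** An odd-dimensional homotopy sphere which bounds a parallelizable manifold is the link of a hypersurface singularity, so it carries a Stein fillable contact structure. Outside dimension 23, the remaining homotopy spheres are known to carry no such structure. We prove that every homotopy sphere of odd dimension at least 5 nevertheless carries a strongly symplectically fillable contact structure, in every homotopy class of almost contact structures. The proof adapts the relation between free circle actions and attaching maps in projective space used by Bauer and Quigley. We show that a twisted circle transfer maps onto the positive stable stems, and we realize its values by circle bundles over closed symplectic manifolds.

## 1. Introduction

A *strong filling* of a closed cooriented contact manifold $(M,\xi)$ is a compact symplectic manifold with oriented boundary $M$ whose symplectic form has, near $M$, a primitive restricting to a positive contact form for $\xi$. Borman, Eliashberg and Murphy [BEM15] showed that every almost contact structure is homotopic to a contact structure. Their structures are overtwisted, and overtwisted structures have no strong fillings [SSZ20]. Which manifolds carry fillable structures is much less well understood, even for homotopy spheres.

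**Question 1.1** (Eliashberg; see [BCS14, BHS23])**.** Which homotopy spheres admit a Stein fillable contact structure?

A homotopy sphere is called *very exotic* if it bounds no parallelizable manifold. Bowden, Crowley and Stipsicz [BCS14] conjectured that very exotic spheres are never Stein fillable, and proved this in many dimensions. Burklund, Hahn and Senger [BHS23] proved it in all large dimensions, and Burklund and Senger [BS24] showed that it fails exactly in dimension 23. Their obstruction depends on a Stein filling having no handles above the middle dimension. It says nothing about the following problem.

**Question 1.2.** Which homotopy spheres admit a strongly fillable contact structure, and in which homotopy classes of almost contact structures?

All the positive results that we know of come from Stein fillings:

1. Odd-dimensional homotopy spheres which bound parallelizable manifolds are Stein fillable [Bri66], and so are certain very exotic 23-spheres [BS24].
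2. On the standard sphere, every almost contact structure which is stably homotopic to the standard one is Stein fillable [DG04, BCS14]. However, for $k\ge2$ there is an almost contact structure on $S^{8k-1}$ which is not [BCS15].

We answer Question 1.2 completely.

**Theorem A.**

1. Every almost contact structure on a homotopy sphere of odd dimension at least 5 is homotopic to a strongly fillable, and hence tight, contact structure.
2. Let $M$ be a closed $(q-1)$-connected $(2q+1)$-manifold with $q\geq3$. The same conclusion holds for every almost contact structure on $M$ which is stably trivial as a complex vector bundle.

For example, the very exotic spheres of dimensions $13+72k$, $15+96k$ and $35+96k$ studied in [BQ26] are strongly fillable, although none of their contact structures is Stein fillable. We make no claim about exact or holomorphic fillings.

The proof has three steps. The first, in Section 2, reduces the theorem to stable homotopy theory. Following Brumfiel [Bru71], Bauer and Quigley [BQ26] identify the sphere carrying a free circle action by following a class on $\mathbb{C}P^n$ along the attaching map of the next cell. They control the result by mapping to topological modular forms; see [BB26, HKX26] for later uses of this method. We use the same kind of boundary map in its dual form, the circle transfer. It is relevant here because the prequantum circle bundle of a closed symplectic manifold is strongly fillable. We then modify the total space by contact surgery, so we do not need to preserve the circle action, or even to make the framing invariant.

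The second step, in Section 3, uses this freedom to twist the transfer. After twisting, a comparison with complex cobordism takes the place of topological modular forms, and it reaches all classes at once. Let $B=\mathbb{C}P^\infty\times BU$, with its line bundle $L$ and its virtual bundle $\zeta$ of rank zero, and put $\tau=(L-1)\otimes\zeta$. If the stable tangent bundle of a closed manifold is pulled back from $\tau$, then the circle bundle of $L$ over that manifold is framed. This defines
$$\mathrm{tr}:\Omega_{n-1}(B,\tau)\longrightarrow\pi_n^s .$$

**Theorem B.** Let $n>0$.

1. The map $\mathrm{tr}$ is surjective. In particular, every class in $\pi_n^s$ is represented by a framed manifold with a free circle action.
2. If $n$ is odd, every class with trivial complex $e$-invariant is the transfer of a torsion class.

This is an analogue for the circle of the Kahn–Priddy theorem [KP72]. The untwisted circle transfer is not surjective [Kna79].

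The third step returns to geometry. Section 4 realizes the kernel of the $e$-invariant by symplectic manifolds, and Section 5 realizes its image. Both use a gluing construction which combines an idea of Lazarev [Laz20] and Conway–Etnyre [CEt20] with the compactification method of Lisca and Matić [LM97].

**1.1. Conventions.** We assume $q\ge3$ throughout. In dimension 5 the only homotopy sphere is $S^5$, and it has only one class of almost contact structures.

Let $\tau$ be a virtual complex bundle over a space $\mathcal B$. A *$(\mathcal B,\tau)$-structure* on a manifold is a map to $\mathcal B$ together with a stable isomorphism of the tangent bundle with the pullback of $\tau$. The bordism groups are $\Omega_n(\mathcal B,\tau)=\pi_n(\mathcal B^{-\tau})$, where $\tau$ is normalized to have rank zero. A structure on a symplectic or contact manifold is *compatible* if it induces the given stable complex structure.

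If $U_0$ and $U_1$ have the same structured boundary, then $U_1\cup-U_0$ is a closed structured manifold. Its stable tangent bundle is obtained by gluing $TU_0$ to $TU_1$ with outward normals matched. Inserting or deleting the double of a cobordism does not change a bordism class.

## 2. Reductions to stable homotopy theory

This section contains the symplectic geometry. We use Eliashberg's existence theorem in the following form [CE12, Thm. 13.1].

**(E)** *Let $Z$ be a compact almost complex cobordism of dimension $2n\geq 6$, built on a possibly empty contact manifold by handles of index at most $n$. Suppose that its almost complex structure extends the one given by the contact structure. Then $Z$ has a Weinstein structure in the given homotopy class, relative to the lower boundary.*

### 2.1. From contact structures to framed bordism

**Definition 2.1.** Let $\mathcal F_{2q+1}\subseteq\pi^s_{2q+1}$ be the set of classes represented by closed, possibly disconnected, strongly fillable contact manifolds with compatible framings.

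This set is closed under addition and $\pi^s_{2q+1}$ is finite, so it is a subgroup. The next proposition is an instance of the surgery method of [BCS14].

**Proposition 2.2.** If $\mathcal F_{2q+1}=\pi^s_{2q+1}$, then Theorem A holds in dimension $2q+1$.

*Proof.* Part (1) follows from part (2), since $\pi_{2q+1}BU=0$. Let $\varphi$ be an almost contact structure on $M$ as in part (2), and choose a compatible framing. By hypothesis there is a framed bordism $Z$ from a strongly fillable $M'$ to $M$.

After surgery in the interior, $Z$ is $q$-connected, and hence so is the pair $(Z,M)$. By Wall's theorem on geometrical connectivity [Wal71], $Z$ is built on $M$ by handles of index greater than $q$. Dually, it is built on $M'$ by handles of index at most $q+1$.

These handles lie in the stable range, so the framing gives an almost complex structure on $Z$ extending that of $M'$. Apply (E) and glue $Z$ to a filling of $M'$. We obtain a strongly fillable contact structure $\xi$ on $M$ which is stably homotopic to $\varphi$.

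The homotopy fibre of $SO(2q+2)/U(q+1)\to SO/U$ is $2q$-connected. Therefore $\varphi$ is homotopic to $\xi\#\varphi'$, where $\varphi'$ is a stably standard almost contact structure on $S^{2q+1}$. By the Filling Theorem of [BCS14], Stein fillability of an almost contact structure depends only on its stable class. So $\varphi'$ is Stein fillable. Connected sums preserve strong fillability. ∎

### 2.2. From circle bundles to the transfer

Suppose that $L$ is a line bundle on $\mathcal B$ and that $\tau$ is trivialized over the circle bundle $S(L)$. For a $(\mathcal B,\tau)$-manifold $N$, this trivialization and the vertical vector field frame $S(L|_N)$. We obtain a homomorphism
$$\mathrm{tr}:\Omega_{n-1}(\mathcal B,\tau)\to\pi_n^s .$$
For $\tau=(L-1)\otimes\zeta$ we always use the tautological trivialization of $L$ over $S(L)$. A line bundle on a symplectic manifold $(X,\omega)$ is *prequantum* if it has a unitary connection with curvature $-2\pi i\omega$.

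**Lemma 2.3.** Let $X^{2q}$ be a closed symplectic manifold with a compatible $(\mathcal B,\tau)$-structure for which $L$ is prequantum. Then $\mathrm{tr}[X]\in\mathcal F_{2q+1}$.

*Proof.* The connection defines a contact structure on $S(L^{-1})\cong S(L)$ whose hyperplane bundle is the pullback of $TX$ [BW58]. The disk bundle of $L^{-1}$ is a strong filling. The resulting compatible framing represents $\pm\mathrm{tr}[X]$. ∎

**Lemma 2.4.** For each finite complex $P$ there is an integer $k>0$ with the following property. If a closed framed manifold maps to $P$, then changing its framing by an element of $k\cdot K^{-1}(P)$ does not change its bordism class.

*Proof.* The Pontryagin–Thom construction depends only on the fibre homotopy class of the framing. The $J$-homomorphism $[P,U]\to[P,SG]$ takes values in a finite group, and we let $k$ be the order of that group. ∎

### 2.3. From bordism classes to Weinstein domains

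The idea of the next proof is to pass through an overtwisted manifold. It comes from [Laz20, CEt20]. We give the details because we must keep track of the bordism class.

**Proposition 2.5.** Let $\mathcal B$ be connected. Every class in $\Omega_{2q}(\mathcal B,\tau)$ is represented by a union $W_1\cup-W_0$ of Weinstein domains with compatible structures, glued along a contactomorphism which preserves the structures.

*Proof. Step 1: a formal splitting.* Choose a connected representative $N$. A handle decomposition gives $N=U_1\cup_Y-U_0$, where each $U_i$ is connected and has handles of index at most $q$. The common boundary $Y$ is connected.

Let $\mathcal T$ be the $2q$-plane bundle on $N$ obtained by gluing $TU_0$ to $TU_1$ with outward normals matched. It has a stable complex structure. Its Euler number $\chi(U_1)-\chi(U_0)$ is congruent to the Chern number $c_q[N]$ modulo 2.

Taking the connected sum of $U_0$ or $U_1$ with a null-bordant framed $S^q\times S^q$ changes this Euler number by $\pm2$, and both signs occur. It preserves the bordism class and the bound on the handles. So we may assume that the Euler number equals $c_q[N]$.

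The only obstruction to destabilizing the complex structure on $\mathcal T$ lies in $H^{2q}(N;\pi_{2q}(SO/SO(2q)))\cong\mathbb Z$. Twice this obstruction is the difference of the two numbers, so it vanishes. Hence $U_0$ and $U_1$ are almost complex and induce the same almost contact structure on $Y$.

By (E), both are Weinstein domains. We get contact structures $\xi_0,\xi_1$ on $Y$, together with a preferred path of almost contact structures joining them. After an isotopy, we may assume that they agree on a Darboux ball, over which the path is constant and the $(\mathcal B,\tau)$-structure is trivial.

*Step 2: a common lower boundary.* In the standard $S^{2q-1}$, choose a loose Legendrian sphere which is formally isotopic to the standard unknot [Mur12]. Contact $(+1)$-surgery on it gives a manifold $Q$ which is overtwisted [CMP19, Thm. 1.1].

There is a Legendrian sphere $\Lambda\subset Q$ along which a Weinstein handle gives a cobordism from $Q$ back to the standard sphere. The standard stable complex trivialization on the sphere extends over this cobordism. Indeed, the obstruction is the rotation class of the loose sphere, which is zero.

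Form $Y^-=Y\#Q$ using the Darboux ball. It has two contact structures $\xi_i^-=\xi_i\#\xi_Q$. They share an overtwisted disk, and they are joined by a formal path which is constant on $Q$. Attaching a handle along $\Lambda$ gives Weinstein cobordisms $H_i$ from $(Y^-,\xi_i^-)$ to $(Y,\xi_i)$. The structure on $Y$ extends over both, and $H_0$ and $H_1$ are the same structured cobordism.

Once an overtwisted disk is fixed, the inclusion of contact structures into almost contact structures is a weak homotopy equivalence [BEM15, Thm. 1.2]. Thus our formal path is homotopic, relative to its endpoints, to a path of contact structures. Gray's theorem turns this path into an isotopy from the identity to a contactomorphism $(Y^-,\xi_0^-)\to(Y^-,\xi_1^-)$.

Use this contactomorphism to identify the lower boundaries of $H_0$ and $H_1$, carrying the structure along the isotopy. Because the isotopy follows the preferred formal path, $-H_1\cup H_0$ is still the double of $H_0$ as a structured manifold.

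*Step 3: a common upper boundary.* The cobordisms $H_0$ and $H_1$ are now given by two Legendrian spheres in a single contact manifold. These spheres have dimension $q-1$, so a small Legendrian isotopy makes them disjoint. Attaching both handles gives a structured Weinstein cobordism
$$H_{01}=H_0\cup C_0=H_1\cup C_1 ,$$
where $C_i$ consists of the handle not contained in $H_i$.

Put $W_i=U_i\cup C_i$. These Weinstein domains have the same structured contact boundary. Inserting and deleting doubles gives
$$
\begin{aligned}
[W_1\cup-W_0]&=[U_1\cup-H_1\cup H_{01}\cup-H_{01}\cup H_0\cup-U_0]\\
&=[U_1\cup-H_1\cup H_0\cup-U_0]=[N].\qquad∎
\end{aligned}
$$

### 2.4. From Weinstein domains to closed symplectic manifolds

Let $G$ be a finite group with regular representation $R$, and let $\chi:G\to S^1$ be a character. Let $B_G$ be a finite $(2q+2)$-skeleton of $BG$. We use the same letter for a unitary representation and its flat bundle on $B_G$, except that the flat bundle of $\chi$ is called $L$.

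A pair of representations $(V,V')$ is *admissible* if:

- $\dim V-\dim V'=q+1$;
- $V$ contains $2q+2$ copies of $R$;
- $V'$ contains a trivial representation $\mathbb C^s$, where $s$ is at least the dimension of every eigenspace in $V$ of every $g\ne1$.

Fix an admissible pair and a class $\theta\in\widetilde K(S^{2q})$. Let $d$ be a multiple of $|G|$, and let $\mathcal L$ be the universal line bundle on $\mathbb CP^\infty$. Put
$$
\begin{aligned}
\mathcal B_0&=B_G\times S^{2q}, & \tau_0&=L\otimes V-V'+\theta,\\
\mathcal B_1&=\mathcal B_0\times\mathbb CP^\infty, & \tau_1&=\mathcal L\otimes V-\mathcal L^d\otimes V'+\theta .
\end{aligned}
$$
The classifying map of $L$ and the flat trivialization of $L^d$ give a map $\iota:(\mathcal B_0,\tau_0)\to(\mathcal B_1,\tau_1)$.

**Proposition 2.6.** Let $y\in\Omega_{2q}(\mathcal B_0,\tau_0)$. For every sufficiently large multiple $d$ of $|G|$, there are closed symplectic manifolds $X_0$ and $X_1$ with compatible $(\mathcal B_1,\tau_1)$-structures such that $\mathcal L$ is prequantum on both and
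$$[X_1]-[X_0]=\iota_*y .$$
The map $X_0\to S^{2q}$ is constant. If $G$ is trivial, then $X_1$ contains an embedded 2-sphere on which $\mathcal L$ has degree one.

*Proof.* Write $y=[W_1\cup-W_0]$ as in Proposition 2.5. We will embed $W_0$ in a projective manifold and then replace it by $W_1$. Steps 1 and 2 are an equivariant form of the method of [LM97], and Step 3 is the Godeaux–Serre construction [Ser58].

Since $W_0$ has the homotopy type of a $q$-complex, we may assume that its map to $S^{2q}$ is constant. After a Weinstein homotopy, $W_0=\{\phi\le0\}$ for a strictly plurisubharmonic function $\phi$ on a Stein manifold $S$ which deformation retracts to $W_0$ [CE12, Thm. 1.1]. Here and below, we carry the gluing map along small deformations and Weinstein homotopies by Gray's theorem. Tildes denote $G$-covers.

*Step 1: equations.* Write $V=V_0\oplus\chi^{-1}$, and let $z_0$ be the coordinate on the last summand. The chart $\{z_0\neq0\}$ of $\mathbb P(V)$ is the representation $A=V_0\otimes\chi$. Over this chart, $z_0$ identifies $\mathcal O(1)$ equivariantly with $\chi$.

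The Stein manifold $\widetilde S$ embeds properly in $\mathbb C^{2q+1}$. Taking all $G$-translates of an embedding gives an equivariant proper embedding $\widetilde S\subset R^{2q+1}\subseteq A$.

The $(\mathcal B_0,\tau_0)$-structure gives a stable equivariant isomorphism of the normal bundle with $V'$. The ranks agree and exceed $q$, so this comes from an actual isomorphism. By the Oka–Grauert principle on $S$, we may take it to be holomorphic. By Cartan's Theorem B, it is the normal derivative of a holomorphic map $F:A\to V'$ vanishing on $\widetilde S$. Averaging makes $F$ equivariant.

*Step 2: a Kähler form.* Choose a constant $C$ and a ball $D\subset A$ about the origin such that $\psi=\log(1+|z|^2)-C$ is less than $-1$ on $\widetilde W_0$ and greater than $1$ near $\partial D$.

Extend $\phi$ to an invariant smooth function on $A$. Let $\rho=\sum|h_j|^2$ be invariant, where the entire functions $h_j$ generate the ideal of $\widetilde S$ over $\overline D$. For large $a$, the function $\phi+a\rho$ is strictly plurisubharmonic near $\widetilde S\cap\overline D$. Take its regularized maximum with $|z|^2-b+a'\rho$, choosing first $b$ and then $a'$ large. This gives an invariant strictly plurisubharmonic function $\Phi$ on $\overline D$ which equals $\phi$ on $\widetilde S\cap\overline D$.

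For small $\epsilon>0$, let $\Psi$ be the regularized maximum of $\epsilon\Phi$ and $\psi$ on $D$, extended by $\psi$ outside $D$. The formula $|z_0|^2=e^{-\Psi}$ defines an invariant metric of positive curvature on $\mathcal O(1)$ over all of $\mathbb P(V)$. On a neighbourhood of $\widetilde W_0$ in $\widetilde S$ we have $\Psi=\epsilon\phi$.

*Step 3: compactification.* Approximate $F$ on $\overline D$ by a Taylor polynomial, which is again equivariant. For every large multiple $d$ of $|G|$, this polynomial homogenizes to an equivariant map $V\to V'$ of degree $d$. Perturb it slightly to a generic such map, and let $\widetilde X_0\subset\mathbb P(V)$ be its zero set.

The invariant forms of degree $d$ have no common zero, as one sees from products of translates of linear forms. The locus where $G$ does not act freely has dimension less than $s$. The $s$ invariant equations therefore make $\widetilde X_0$ miss that locus.

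At a point with free orbit, equivariant maps of degree $d$ take arbitrary values, by interpolation and averaging. Bertini's theorem then shows that $\widetilde X_0$ is smooth of dimension $q$.

Thus $X_0=\widetilde X_0/G$ is a closed Kähler manifold, with prequantum bundle $\mathcal L=\mathcal O(1)/G$. The Euler sequence and the derivative of the equations give a compatible $(\mathcal B_1,\tau_1)$-structure, with constant map to $S^{2q}$.

Near $\widetilde W_0$, the set $\widetilde X_0$ is a small perturbation of $\widetilde S$. So $X_0$ contains a copy of $W_0$, bounded by a level set of $\Psi$, and the structure restricts to the given one. On this copy, $\mathcal L$ is the flat bundle $L$ with its connection modified by the Liouville form $\lambda$ associated with $\Psi$.

*Step 4: replacement.* Scale down the Liouville form of $W_1$ and attach a piece of the symplectization, so that it agrees with $\lambda$ near the boundary. Then
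$$X_1=(X_0\smallsetminus\operatorname{int}W_0)\cup W_1$$
is symplectic. Extend $\mathcal L$ over $W_1$ as the flat bundle $L$, with its connection modified by the Liouville form of $W_1$. This is a prequantum bundle. The structures glue, and $[X_1]-[X_0]=\iota_*[W_1\cup-W_0]$.

If $G$ is trivial, the Lefschetz theorem gives an embedded 2-sphere of degree one in $X_0$. The domain $W_0$ has a $q$-dimensional spine and $q+2<2q$, so the sphere can be pushed off $W_0$. It then lies in $X_1$. ∎

### 2.5. Summary

By Proposition 2.2, it is enough to show that $\mathcal F_{2q+1}=\pi^s_{2q+1}$. Lemma 2.3 places the transfer of a symplectic manifold in $\mathcal F_{2q+1}$. Proposition 2.6 writes bordism classes as differences of symplectic manifolds, provided that the line bundle and the twisting come from a finite group, up to a term on the top cell. It remains to find enough classes of this kind.

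## 3. The twisted transfer and the Adams spectral sequence

We now prove Theorem B. Let $B$, $L$, $\zeta$ and $\tau$ be as in the introduction, and put $\tau'=\tau+L-1$. The pair formed by the disk and circle bundles of $L$ gives a cofibre sequence
$$S(L)^{-\tau'}\to B^{-\tau'}\to\Sigma^2B^{-\tau}.$$
The trivialization of $\tau'$ over $S(L)$ gives a map from the first term to the sphere spectrum $\mathbb S$. Pushing out along it, we obtain a cofibre sequence
$$\mathbb S\to T\to\Sigma^2B^{-\tau}.\tag{1}$$
Its connecting map sends $N$ to the framed boundary of the disk bundle of $L|_N$, so it induces $\pm\mathrm{tr}$. The spectrum $T$ is of finite type and has only even cells. The generator $U\in H^0(T)$ pulls back to the Thom class of $B^{-\tau'}$.

Fix a prime $p$, and use mod $p$ cohomology in this section. Let $\mathcal A$ be the Steenrod algebra and $\mathcal E\subset\mathcal A$ the exterior algebra on the Milnor primitives. Put $\mathcal P=\mathcal A/\!/\mathcal E$. Then $H^*BP\cong\mathcal P$, and $\mathcal A$ acts on $H^*T$ through $\mathcal P$.

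### 3.1. Steenrod operations on the bottom class

**Lemma 3.2.** The map $\mathcal P\to H^*T$ given by $a\mapsto aU$ is injective.

*Proof.* The dual of $\mathcal P$ is $\mathcal P_*=\mathbb F_p[t_1,t_2,\dots]$. Put
$$\gamma(y)=1+\sum_{i\geq1}t_iy^{p^i-1},\qquad \gamma(y)^{-1}=\sum_{k\ge0}b_ky^k .$$
On the Thom class of a line bundle with first Chern class $y$, an operation $a$ acts as multiplication by $\langle a,\gamma(y)\rangle$.

Pull $U$ back along the map $(\mathbb CP^\infty)^{r+1}\to B$ which classifies $L$ and $\zeta=-\sum_{i=1}^r(L_i-1)$. Write $x=c_1(L)$ and $y_i=c_1(L_i)$. Since
$$-\tau'=-(L-1)+\sum_i(LL_i-L-L_i+1),$$
the operation $a$ acts on the Thom class as multiplication by
$$\Big\langle a,\ \gamma(x)^{-1}\prod_{i=1}^r\frac{\gamma(x+y_i)}{\gamma(x)\gamma(y_i)}\Big\rangle .\tag{2}$$
The series $y\gamma(y)$ is additive. Hence
$$\frac{\gamma(x+y)}{\gamma(x)\gamma(y)}=\sum_kb_k\,h_k(x,y),\qquad h_k=\frac{xy^k+yx^k}{x+y}.$$
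Only indices $k$ divisible by $p-1$ occur. We have $h_0=1$, and $h_1=0$ when $p=2$. For the remaining indices, $h_k$ is a polynomial of degree $k-1$ in $y$. So the nonzero $h_k$ are linearly independent over $\mathbb F_p[x]$.

Suppose that $a$ is homogeneous and $aU=0$. Then (2) vanishes for every $r$. By linear independence,
$$\langle a,\gamma(x)^{-1}b_{k_1}\cdots b_{k_r}\rangle=0\qquad\text{for all }r\geq0\text{ and }k_1,\dots,k_r\ge2 .$$
Let $\mathcal R\subseteq\mathcal P_*$ be the subalgebra generated by the $b_k$ with $k\ge2$. The coefficients of $x^0$ and $x^1$ show that $a$ annihilates $\mathcal R+b_1\mathcal R$.

Now $b_{p^i-1}+t_i$ is a polynomial in $t_1,\dots,t_{i-1}$, so the $b_{p^i-1}$ generate $\mathcal P_*$. If $p$ is odd, this gives $\mathcal R=\mathcal P_*$. If $p=2$, we also have $b_2=b_1^2$, and so $\mathcal R+b_1\mathcal R=\mathcal P_*$. In both cases $a=0$. ∎

### 3.2. A map from complex cobordism

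We need the self-injectivity of Steenrod-type algebras, due to Adams–Margolis [AM71] and Moore–Peterson [MP73]. We recall the argument for $\mathcal P$.

The algebra $\mathcal P$ is an increasing union of finite Hopf subalgebras $\mathcal P(n)$. It is free, and hence injective, over each of them. Given a $\mathcal P$-linear map from a submodule of a graded module $M$ to $\mathcal P$, consider its $\mathcal P(n)$-linear extensions to $M$. These form a decreasing sequence of nonempty closed subsets of the compact space of graded linear maps $M\to\mathcal P$. Any point of the intersection is a $\mathcal P$-linear extension. So $\mathcal P$ is an injective graded $\mathcal P$-module.

**Proposition 3.3.** The map $\mathbb S\to T^\wedge_p$ factors through the unit $\mathbb S\to MU$.

*Proof.* By Lemma 3.2 and injectivity, there is a $\mathcal P$-linear map $\varrho:H^*T\to\mathcal P$ with $\varrho(U)=1$. We regard it as a class in the Adams spectral sequence
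$$\operatorname{Ext}^{s,t}_{\mathcal A}(H^*T,H^*BP)\Longrightarrow[\Sigma^{t-s}BP,T^\wedge_p].$$
Because $\mathcal P$ is injective, change of rings gives
$$\operatorname{Ext}^s_{\mathcal A}(H^*T,\mathcal P)\cong\operatorname{Hom}_{\mathcal P}\big(\operatorname{Tor}_s^{\mathcal A}(\mathcal P,H^*T),\mathcal P\big).$$
The algebra $\mathcal E$ acts trivially on $H^*T$, so as graded vector spaces
$$\operatorname{Tor}_s^{\mathcal A}(\mathcal P,H^*T)\cong\operatorname{Tor}_s^{\mathcal E}(\mathbb F_p,\mathbb F_p)\otimes H^*T .$$
The generators of $\mathcal E$ have odd degree. Hence this group lies in degrees congruent to $s$ modulo 2, and the $E_2$-term vanishes for odd $t-s$.

The spectral sequence therefore collapses. It is conditionally convergent, so it converges strongly [Boa99]. Thus $\varrho$ is induced by a map $BP\to T^\wedge_p$. After multiplying by a $p$-adic unit, this map extends the inclusion of the bottom cell. Compose it with $MU\to BP$. ∎

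*Proof of Theorem B.* We may assume that $x\in\pi_n^s$ is $p$-primary. It maps to zero in the torsion-free group $\pi_nMU$. By Proposition 3.3 it maps to zero in $\pi_n(T)\otimes\mathbb Z_p$, and hence in $\pi_nT$. Part (1) follows from the long exact sequence of (1).

For part (2) we use two results of Conner and Floyd [CF66, §§15–16]. If a framed manifold representing $x$ bounds a stably complex manifold $W$, then $e_{\mathbb C}(x)$ is the relative Todd genus of $W$ modulo $\mathbb Z$, up to a sign convention. If this genus is an integer, then $W$ has the Chern numbers of a closed stably complex manifold.

So when $e_{\mathbb C}(x)=0$, we may choose $W$ with all Chern numbers zero. It then represents a torsion class in $\pi_{n+1}(MU/\mathbb S)$ with boundary $x$. Proposition 3.3 gives a map $MU/\mathbb S\to(\Sigma^2B^{-\tau})^\wedge_p$ which is compatible with the connecting maps. The image of $[W]$ is a torsion element of $\pi_{n-1}(B^{-\tau})\otimes\mathbb Z_p$. By finite generation, it is a $p$-primary torsion element of $\pi_{n-1}(B^{-\tau})$, and its transfer is $\pm x$. ∎

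## 4. Analysis of the kernel of the $e$-invariant

### 4.1. Reduction to finite groups

**Lemma 4.1.** Let $x\in\pi^s_{2q+1}$ be $p$-primary with $e_{\mathbb C}(x)=0$. Then there are a finite group $G$, a character $\chi$ and a virtual representation $\zeta$ such that $x$ is the transfer of a class in $\Omega_{2q}(B_G,(L-1)\otimes\zeta)$.

*Proof.* By Theorem B, $x=\mathrm{tr}(y)$ for a $p$-primary torsion class $y\in\pi_{2q}(B^{-\tau})$.

Choose a prime $\ell\ne p$, and let $\Gamma=\mu_{p^\infty}\times GL(\overline{\mathbb F}_\ell)$. The inclusion $\mu_{p^\infty}\subset S^1$ and the Brauer lift define a map $B\Gamma\to B$. By Quillen's theorem [Qui71], this map is an isomorphism on mod $p$ homology.

The cofibre of $B\Gamma^{-\tau}\to B^{-\tau}$ is therefore bounded below with trivial mod $p$ homology. Multiplication by $p$ is bijective on its homotopy groups. So $y$ maps to zero there, and $y$ lifts to $B\Gamma^{-\tau}$.

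A manifold representing the lift maps to $BG$ for some finite subgroup $G\subset\Gamma$. On $BG$, the bundle $L$ comes from a character and the Brauer lift comes from a virtual representation. Finally, $BG$ may be replaced by its skeleton $B_G$. ∎

### 4.2. Geometric consequence

**Proposition 4.2.** The kernel of $e_{\mathbb C}:\pi^s_{2q+1}\to\mathbb Q/\mathbb Z$ is contained in $\mathcal F_{2q+1}$.

*Proof.* It suffices to treat a $p$-primary class $x$. Write $x=\mathrm{tr}(y)$ as in Lemma 4.1.

Let $P\to B_G$ be the circle bundle of $L$, and let $k$ be the integer given by Lemma 2.4 for $P$. The class $R-|G|\in\widetilde K(B_G)$ is torsion, because it comes from a flat bundle on a finite complex. Replacing $k$ by a multiple, we may assume that $k$ annihilates this class.

Choose multiples $c_0<c$ of $k$ such that $\zeta+c_0R$ is an actual representation. Put
$$V=\zeta+cR,\qquad V'=\zeta+c_0R+\mathbb C^s,\qquad s=(c-c_0)|G|-q-1 .$$
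An element $g\neq1$ has eigenspaces of dimension at most $|G|/2$ in $R$. Hence $(V,V')$ is admissible when $c$ is large.

The bundles $V$ and $V'$ are stably isomorphic over $B_G$, and we fix such an isomorphism. Together with an isomorphism of representations $\chi\otimes R\cong R$, it gives stable isomorphisms
$$(L-1)\otimes\zeta\cong L\otimes V-V\cong L\otimes V-V'.$$
We may thus regard $y$ as a class in $\Omega_{2q}(\mathcal B_0,\tau_0)$, with $\theta=0$.

Apply Proposition 2.6 with $d$ a large multiple of $k|G|$. Over $S(\mathcal L)$, trivialize $\tau_1=\mathcal L\otimes V-\mathcal L^d\otimes V'$ using the tautological trivialization of $\mathcal L$ and the chosen isomorphism between $V$ and $V'$. This defines a transfer on $\Omega_{2q}(\mathcal B_1,\tau_1)$. By Lemma 2.3,
$$\mathrm{tr}(\iota_*y)=\mathrm{tr}[X_1]-\mathrm{tr}[X_0]\in\mathcal F_{2q+1}.$$

It remains to compare $\mathrm{tr}(\iota_*y)$ with $x$. They are represented by the same manifold, which maps to $P$. Up to signs, the two framings differ by
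$$c\,g_1+\frac d{|G|}\,g_2\in K^{-1}(P).$$
Here $g_1$ compares the flat and the tautological isomorphisms $L\otimes R\cong R$. The class $g_2$ is scalar multiplication on $V'$ by the function $P\to S^1$ which compares the flat and the tautological trivializations of $L^{|G|}$. Both coefficients are multiples of $k$, so Lemma 2.4 gives $\mathrm{tr}(\iota_*y)=x$. ∎

## 5. Analysis of the image of the $e$-invariant

Let $\mathrm B_j$ denote the Bernoulli numbers. The Todd class satisfies
$$\log\mathrm{Td}=\sum_j\kappa_j\,\mathrm{ch}_j,\qquad \kappa_1=\tfrac12,\qquad \kappa_j=-\mathrm B_j/j\quad(j\ge2).$$
In particular, $\kappa_j=0$ for odd $j\geq3$. The image of $e_{\mathbb C}:\pi^s_{2q+1}\to\mathbb Q/\mathbb Z$ is cyclic, with the following generator [Ada66, CF66].

| $q \bmod 4$ | $0$ | $1$ | $2$ | $3$ |
|---|---|---|---|---|
| generator | $1/2$ | $\kappa_{q+1}$ | $0$ | $\kappa_{q+1}/2$ |

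Consider the standard contact sphere, with its framing changed by a generator of $\pi_{2q+1}U$. It has $e$-invariant $\pm\kappa_{q+1}$, which settles the case $q\equiv1\pmod4$. For $q\equiv0,3\pmod 4$ we use the term $\theta$ in Proposition 2.6.

### 5.1. Changing the tangent bundle on the top cell

Let $t$ generate $\widetilde K(S^{2q})$.

**Lemma 5.1.** Suppose that a closed stably complex manifold $N^{2q}$ has stable tangent bundle $f^*(mt)$, for an integer $m$ and a map $f:N\to S^{2q}$ of degree one. Then $e_{\mathbb C}(\mathcal F_{2q+1})$ contains
$$\frac m2\,(\kappa_{q+1}+a\kappa_q)$$
for some odd integer $a$.

*Proof.* We begin with a general formula. Let $X^{2q}$ be a closed manifold with stable tangent bundle $(\mathcal L-1)\otimes\zeta$, and put $x=c_1(\mathcal L)$. Define classes $a_j\in H^{2j-2}(X;\mathbb Q)$ by
$$\sum_ja_j=\frac{e^x-1}{x}\,\mathrm{ch}(\zeta+1).$$
Relative to the framing on its boundary, the tangent bundle of the disk bundle of $\mathcal L$ has Chern character $u\sum a_j$. Here $u$ is the Thom class, which satisfies $u^2=xu$. Computing the relative Todd genus gives, up to a universal sign,
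$$e_{\mathbb C}(\mathrm{tr}[X])=\int_X\sum_{r\ge1}\frac{x^{r-1}}{r!}\Big(\sum_j\kappa_ja_j\Big)^r .\tag{3}$$

Now apply Proposition 2.6 to $[N]$, with $G$ trivial, $\theta=mt$, $V=\mathbb C^c$ and $V'=\mathbb C^s$. Choose $c$ and $d$ even, and put
$$\zeta_1=c-s(1+\mathcal L+\dots+\mathcal L^{d-1}).$$
In reduced $K$-theory we then have
$$TX_0=(\mathcal L-1)\zeta_1,\qquad TX_1=(\mathcal L-1)\zeta_1+m\,f_1^*t .$$
The relation $[X_1]-[X_0]=\iota_*[N]$ shows that the map $f_1:X_1\to S^{2q}$ has degree one. It also shows that $\int_{X_1}x^q=\int_{X_0}x^q$, since $x$ vanishes on $N$.

The class $c_1(X_1)=(c-sd)x$ is even. So the 2-sphere of degree one in $X_1$ has trivial normal bundle. Collapsing onto its normal disk gives a map $X_1\to S^{2q-2}$. Let $\zeta_0$ be the pullback of the Bott class under this map.

The class $w=\mathrm{ch}(\zeta_0)$ is Poincaré dual to the sphere, so $\int xw=1$ and $w^2=0$. By Bott periodicity on $S^2_+\wedge S^{2q-2}$, we have $(\mathcal L-1)\zeta_0=f_1^*t$, after choosing the sign of $t$. Therefore
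$$TX_1=(\mathcal L-1)(\zeta_1+m\zeta_0).$$
Lemma 2.3 now places the transfers of both $X_0$ and $X_1$ in $\mathcal F_{2q+1}$.

Compare the two instances of (3). The terms which do not involve $w$ are the same multiple of $\int x^q$, so they cancel. Adding $m\zeta_0$ changes $a_q$ by $mw$ and changes $a_{q+1}$ by $mxw/2$. The term $r=1$ then contributes $m\kappa_{q+1}/2$, and the term $r=2$ contributes $m\kappa_1a_1\kappa_q$. Higher terms contribute nothing, for degree reasons. Finally, $a_1=c-sd+1$ is odd. ∎

### 5.2. Geometric consequences

**Proposition 5.2.** We have $e_{\mathbb C}(\mathcal F_{2q+1})=e_{\mathbb C}(\pi^s_{2q+1})$.

*Proof.* Only the cases $q\equiv0,3\pmod4$ remain.

Let $q\equiv3\pmod4$. Then $\widetilde{KO}(S^{2q})=0$, so $t$ defines a stable complex structure on $S^{2q}$. Lemma 5.1 with $m=1$ gives the value $\kappa_{q+1}/2$.

Let $q\equiv0\pmod4$. The image of $J$ in $\pi^s_{2q-1}$ has even order $j$, equal to the denominator of $\mathrm B_q/2q$ [Ada66, Qui71]. By [MK60], there is a closed $2q$-manifold whose stable tangent bundle is the pullback, under a map of degree one, of $j$ times a generator of $\widetilde{KO}(S^{2q})$.

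The real bundle underlying $t$ is twice a generator. So this manifold satisfies the hypothesis of Lemma 5.1 with $m=\pm j/2$. The number $m\kappa_q$ is, up to sign, the numerator of $\mathrm B_q/2q$, which is odd. Since $\kappa_{q+1}=0$, the lemma gives the value $1/2$. ∎

*Proof of Theorem A.* By Propositions 4.2 and 5.2, the subgroup $\mathcal F_{2q+1}$ contains the kernel of $e_{\mathbb C}$ and maps onto its image. It is therefore all of $\pi^s_{2q+1}$. Proposition 2.2 gives the required strongly fillable contact structures, and they are tight by [SSZ20]. ∎
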